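\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Fix}{\operatorname{Fix}}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{Transverse vector fields and diffeomorphisms without periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the Lefschetz theorem that treats all periods at once. A diffeomorphism of a closed simply connected manifold of dimension at least $7$ is isotopic to one without periodic points if and only if the Lefschetz numbers of all its iterates vanish. This solves the Seifert problem for vector fields transverse to a codimension one foliation having such a manifold as a leaf. We also determine when an isotopy class contains a diffeomorphism with finitely many periodic points, and how slowly the number of hyperbolic periodic points can grow.
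\end{abstract}

\maketitle

\section{Introduction}

Seifert \cite{Sei} asked whether a non--singular vector field on $\mathbb S^3$ must have a closed orbit. The plugs of Wilson \cite{Wil} and K.~Kuperberg \cite{Kup} give a strong negative answer: in dimension at least $3$, a homotopy can remove all closed orbits. Peralta--Salas, del Pino and Presas \cite{PPP} showed that this remains true, even in families, for vector fields \emph{tangent} to a foliation with leaves of dimension at least $3$.

Vector fields \emph{transverse} to a codimension one foliation behave differently (see \cite{BR} for recent work on foliations that force closed orbits). Plugs cannot be used, because they make orbits turn back. There is also a genuine obstruction. Suppose that the foliation is a fibration over the circle with fibre $M$. Closed orbits then correspond to periodic points of the return map $f$, which ranges over an isotopy class of diffeomorphisms of $M$. They must exist as soon as one of the Lefschetz numbers
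\[ L(f^k)=\sum_j(-1)^j\tr\big(f_*^k: H_j(M;\mathbb Q)\to H_j(M;\mathbb Q)\big),\qquad k\geq1, \]
is non--zero. Fuller \cite{Ful} observed that this happens whenever $\chi(M)\neq0$. Our main result is that nothing else obstructs. All manifolds, maps and isotopies are $C^\infty$.

\begin{theorem}\label{thm:main}
Let $M$ be a closed simply connected manifold of dimension $n\geq7$. A diffeomorphism $f$ of $M$ is isotopic to a diffeomorphism without periodic points if and only if $L(f^k)=0$ for all $k\geq1$.
\end{theorem}

\begin{corollary}\label{cor:foliation}
Let $\mathcal F$ be a cooriented codimension one foliation of a closed connected manifold of dimension at least $8$, with a compact simply connected leaf. Then $\mathcal F$ admits a transverse vector field without closed orbits if and only if the Lefschetz numbers of all the iterates of its monodromy vanish.
\end{corollary}

Indeed, $\mathcal F$ is a fibration over the circle by Reeb stability, and every diffeomorphism isotopic to the monodromy is the return map of a transverse vector field.

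Theorem \ref{thm:main} is the case of empty matrices in the following statement. Write $|A|$ for the matrix whose entries are the absolute values of those of $A$.

\begin{theorem}\label{thm:general}
Let $M$ and $f$ be as in Theorem \ref{thm:main}. Let $A_+$ and $A_-$ be square integer matrices such that $L(f^k)=\tr A_+^k-\tr A_-^k$ for all $k\geq1$. Then $f$ is isotopic to a diffeomorphism $g$ whose periodic points are all hyperbolic, and
\[ \#\Fix(g^k)=\tr|A_+|^k+\tr|A_-|^k\qquad\text{for all }k\geq1. \]
\end{theorem}

Shub and Sullivan \cite{SS1} proved that a $C^1$ self--map of a closed manifold with unbounded Lefschetz numbers has infinitely many periodic points. Theorem \ref{thm:general} yields the converse. It also shows that the obvious bound $\#\Fix(g^k)\geq|L(f^k)|$, valid when the periodic points are hyperbolic, gives the optimal growth rate.

\begin{corollary}\label{cor:finite}
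With $M$ as above, $f$ is isotopic to a diffeomorphism with finitely many periodic points if and only if the sequence $L(f^k)$ is bounded.
\end{corollary}

\begin{corollary}\label{cor:growth}
With $M$ as above, let $\lambda=\max\{1,\limsup_k|L(f^k)|^{1/k}\}$. For every $\epsilon>0$, $f$ is isotopic to a diffeomorphism $g$ whose periodic points are hyperbolic and satisfy $\#\Fix(g^k)=O((\lambda+\epsilon)^k)$.
\end{corollary}

\begin{remark}
The dynamics of $g$ need not be simple. Let $M$ be the connected sum of two copies of $\mathbb S^3\times\mathbb S^4$, and let $f$ preserve the orientation and act on $H_3(M)$ by a hyperbolic matrix $A\in SL(2,\Z)$. Then $L(f^k)=\tr A^{-k}-\tr A^k=0$, so Theorem \ref{thm:main} applies. Yet every diffeomorphism isotopic to $f$ has positive topological entropy, by Yomdin's theorem \cite{Yom}.
\end{remark}

The closest earlier results are of two kinds. Jezierski \cite{Jez} proved a converse to the Lefschetz--Nielsen theorem for continuous maps, up to homotopy, and for the divisors of one fixed period. See \cite{GJ} for smooth maps and \cite{MP} for a homotopy theoretic treatment. These results give no control as the period tends to infinity. On the other hand, Smale \cite{Sma} and Shub and Sullivan \cite{SS2} constructed representatives of an isotopy class in which all periods are under control. Those are structurally stable, so they always have periodic points. They have finitely many only if they are Morse--Smale, which requires $f_*$ to be quasi--unipotent and a further obstruction to vanish \cite{FS}. For $f$ isotopic to the identity, Theorem \ref{thm:main} follows by taking the time one map of Wilson's flow. To our knowledge, the general case is new.

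Our starting point is the handle theoretic method of \cite{SS2}. Using a theorem of Almkvist \cite{Alm}, we arrange the handles in pairs of consecutive indices on which $f$ acts by equal matrices. Each pair is merged into one of Asimov's round handles \cite{Asi}, which carries an angular coordinate. The key step, in Section \ref{sec:round}, is to isotope $f$ so that it advances this angle by a fixed irrational amount along every orbit that stays among these handles. Irrational rotation thus plays the role that it has in Wilson's plug, now over a horseshoe.

We do not treat dimensions below $7$ or non--trivial fundamental groups. Unlike \cite{PPP}, we make no claim about families.

\section{Setup and applications}\label{sec:setup}

From now on $M$ is closed and simply connected, $n=\dim M\geq7$, and $\alpha$ is a fixed irrational number. We write $\mathbb S^1=\R/\Z$. Homology has integer coefficients, and handle theory is used as in \cite{Mil}.

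A \emph{trapping region} for $f$ is a compact codimension zero submanifold $N\subset M$, with connected and simply connected boundary, such that $f(N)\subset\Int N$. A periodic orbit is either contained in $N$ or disjoint from it. A \emph{layer} is a pair $(N_+,N_-)$ of trapping regions with $N_-\subset\Int N_+$. The periodic points \emph{of the layer} are those in $N_+\setminus N_-$. We set
\[ W=N_+\setminus\Int N_-,\qquad \Omega=\Int N_+\setminus f(N_-). \]
By van Kampen's theorem, a region of $M$ bounded by disjoint simply connected hypersurfaces is simply connected. This applies to $W$, to $\Omega$, and to $N_\pm\setminus f(N_\pm)$.

A \emph{modification} of $f$ in the layer is a map $g=\phi\circ f$, where $\phi$ is isotopic to the identity relative to $M\setminus\Omega$. Then $g=f$ on $N_-$. Trapping regions contained in $N_-$ or containing $N_+$ remain trapping, and the action on the homology of pairs of such regions is unchanged. So are the periodic orbits outside the layer, together with the germ of the map along them. Hence the layers of a nested sequence of trapping regions can be modified one after another. A modification in a layer is also a modification in any larger layer.

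Given a handle decomposition of $W$, choose a corresponding Morse function $F:W\to[0,1]$ and a descending gradient--like vector field. Rescale the field so that it vanishes to infinite order on $\partial W$, and extend it by zero. Its flow is denoted $\psi_t$, and the unstable and stable manifolds of a critical point $p$ are denoted $W^u(p)$ and $W^s(p)$. Both $\psi_T\circ f$ and $f\circ\psi_T$ are modifications of $f$.

For a regular sublevel set $N=N_-\cup\{F\leq c\}$, $0<c<1$, let $A(N)$ be the union of $N_-$ and the unstable manifolds of the critical points in $N$. Let $B(N)$ be the union of the stable manifolds of the other critical points.

\begin{lemma}\label{lem:push}
If $f(A(N))\cap B(N)=\emptyset$, then $\psi_T\circ f\circ\psi_T$ maps $N$ into $\Int N$ for all large $T$.
\end{lemma}
\begin{proof}
The compact sets $\psi_T(N)$ decrease to $A(N)$, and $B(N)$ is closed in $\Int N_+$. So for large $T$ the sets $f(\psi_T(N))$ lie in a fixed compact subset of $\Int N_+\setminus B(N)$. The flow carries this subset into $\Int N$.
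\end{proof}

The next two propositions are relative forms of constructions in \cite{Sma,SS2}. Suppose first that the handles of $W$ are ordered by index, with indices in $[2,n-2]$. Let $M_k$ be the union of $N_-$ and the handles of index at most $k$, and let $C_k=H_k(M_k,M_{k-1})$. Attaching a handle with index in $[2,n-3]$ keeps the boundary connected and simply connected, so each $\partial M_k$ has these properties.

\begin{proposition}\label{prop:chain}
After a modification, all the $M_k$ are trapping regions, so that $f$ induces a chain map $\tau:C\to C$. Every chain map that is chain homotopic to $\tau$ is induced in this way by some modification of $f$.
\end{proposition}
\begin{proof}
Write $A_k=A(M_k)$ and $B_k=B(M_k)$. By general position, a small modification achieves
\begin{equation}\label{eq:cellular}
f(A_j)\cap B_j=\emptyset\qquad\text{for all }j.
\end{equation}
Lemma \ref{lem:push} gives the first claim. Whenever \eqref{eq:cellular} holds, the entries of the resulting chain map are the intersection numbers of $f(W^u(p))$ with $W^s(q)$, for $p$ and $q$ of equal index.

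It now suffices to change $\tau$ by $\partial h+h\partial$, where $h$ has a single non--zero entry $\pm1$, from a point $p$ of index $k$ to a point $q$ of index $k+1$. Join $f(W^u(p))$ to $W^s(q)$ by an embedded arc in $\Omega$ that otherwise avoids $f(A_k)\cup B_k$. This is possible because both sets have codimension at least $3$ in $\Omega$. Push a finger of $f(W^u(p))$ along the arc and slightly beyond its end. The finger crosses $W^s(q)$ once, with a sign that we choose by framing the arc.

This isotopy is supported away from $f(A_{k-1})$ and $B_{k+1}$. Hence \eqref{eq:cellular} holds throughout, except for $j=k$ at the instant of the crossing. The inclusion of $M_j$ in $N_+\setminus B_j$ is a homotopy equivalence. So the isotopy is a cellular homotopy, and the chain homotopy that it defines is $h$.
\end{proof}

\begin{proposition}\label{prop:single}
Suppose that all the handles of $W$ have the same index $k\in[3,n-3]$. Let $A$ be the matrix of $f_*$ on $H_k(N_+,N_-)$ in the basis given by the handles.
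\begin{enumerate}
\item[i.] Consider an increasing sequence of sets of handles, each spanning an $f_*$--invariant subgroup. After a modification, the union of $N_-$ with each of these sets is a trapping region.
\item[ii.] After a modification, the periodic points of the layer are hyperbolic, and exactly $\tr|A|^m$ of them are fixed by $f^m$, for every $m\geq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
The manifolds $f(W^u(p_a))$ and $W^s(p_b)$ are connected, have codimension at least $3$, and lie in the simply connected manifold $\Omega$. By the Whitney trick, we may assume that they meet transversely in exactly $|A_{ba}|$ points. Part (i.) follows from Lemma \ref{lem:push}, with the handles attached in the given order.

Part (ii.) is the usual horseshoe construction \cite{Sma,SS2}. Regard the intersection points as the edges of a graph with vertices $p_a$. Around each of them take a small box with axes along the two manifolds. For large $T$, every periodic orbit of $f\circ\psi_T$ in the layer stays in these boxes; the argument is given at the end of Section \ref{sec:round}. By the inclination lemma, the box of an edge ending at $p_a$ is mapped once across the box of each edge starting at $p_a$, hyperbolically, and it misses the other boxes. The invariant set in the boxes is therefore hyperbolic and conjugate to the edge shift of $|A|$.
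\end{proof}

The following proposition is the heart of the paper. It is proved in Section \ref{sec:round}.

\begin{proposition}\label{prop:round}
Let $2\leq i\leq n-3$. Suppose that $W$ consists of $m$ handles of index $i$ and $m$ handles of index $i+1$, with zero differential. Suppose that $f_*$ has the same matrix on $H_i(N_+,N_-)$ and on $H_{i+1}(N_+,N_-)$, in the bases given by the handles. Then $f$ has a modification with no periodic points in the layer.
\end{proposition}

To reduce to this situation we need some algebra. Let $\mathcal E$ be the category of pairs $(P,\tau)$, where $P$ is a finitely generated free abelian group and $\tau$ is an endomorphism of $P$. Let $G$ be the Grothendieck group of $\mathcal E$ with respect to direct sums. Let $K$ be its quotient by the relations $[E]=[X]+[Y]$, one for each exact sequence $0\to X\to E\to Y\to0$ in $\mathcal E$. Almkvist's theorem \cite{Alm} says that the characteristic polynomial
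\[ K\to\mathbb Q(t)^\times,\qquad (P,\tau)\mapsto\det(t-\tau), \]
is an injective homomorphism.

\begin{lemma}\label{lem:algebra}
Let $C$ be a complex in $\mathcal E$ with degrees in $[2,n-2]$, such that $\prod_k\det(t-\tau|_{C_k})^{(-1)^k}=1$. Then there are an acyclic complex $D$ in $\mathcal E$, with degrees in $[2,n-2]$, and an exact sequence of complexes in $\mathcal E$
\[ 0\to U\to C\oplus D\to L\to0 \]
such that $U_2=0$, $L_{n-2}=0$, and $L_k\cong U_{k+1}$ in $\mathcal E$ for $2\leq k\leq n-3$.
\end{lemma}
\begin{proof}
Begin with $U_{n-2}=C_{n-2}$, $U_{n-3}=\ker(\partial|_{C_{n-3}})$, and $U_k=0$ otherwise. Then $L=C/U$ is a complex in $\mathcal E$. Let $I=\{2,\dots,n-3\}$, and define $\delta\in G^I$ by $\delta_k=[L_k]-[U_{k+1}]$. The image of $\sum(-1)^k\delta_k$ in $K$ is $\sum(-1)^k[C_k]$, which vanishes by Almkvist's theorem.

Let $\Lambda\subset G^I$ be generated by the vectors $([D_k])_{k\in I}$, where $D$ is acyclic with degrees in $I$. The two--term complexes $X\xrightarrow{\mathrm{id}}X$ show that every vector $v$ is congruent modulo $\Lambda$ to $(\sum(-1)^kv_k,0,\dots,0)$. Since $n\geq7$, any short exact sequence can be placed in the degrees $4,3,2\in I$. Thus $\Lambda$ contains every vector whose alternating sum vanishes in $K$. In particular $\delta\in\Lambda$.

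So there are acyclic complexes $D'$ and $D''$ with degrees in $I$, and an object $Z$, such that
\[ L_k\oplus D''_k\oplus Z\cong U_{k+1}\oplus D'_k\oplus Z\qquad\text{for all }k\in I. \]
Add to both $D'$ and $D''$ an acyclic complex that has $Z$ as a summand in every degree in $I$. We may then omit $Z$ from the formula. Let $D'[1]$ be $D'$ shifted up by one degree. Take $D=D''\oplus D'[1]$, and enlarge $U$ by the summand $D'[1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general} (assuming Proposition \ref{prop:round})]
\emph{The two ends.} By the disc theorem, we may assume that $f$ acts on each of two disjoint balls as the identity or as a reflection. In these balls choose tubes $T_-$ and $T_+$, copies of $\mathbb S^3\times\mathbb D^{n-3}$, on which $f(z,y)=(z,ry)$ with $r\in O(n-3)$. Here $\mathbb S^3\subset\mathbb C^2$. After a further isotopy, both $f|_{T_-}$ and $f^{-1}|_{T_+}$ are given by
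\[ (z,y)\mapsto(e^{2\pi\sqrt{-1}\,\alpha}z,\ ry/2). \]
Then $N_-=T_-$ and $N_+=M\setminus\Int T_+$ form a layer, and there are no periodic points outside it. The homology of $N_-$ lies in degrees $0$ and $3$, and that of $(M,N_+)$ in degrees $n-3$ and $n$. In each case $f$ acts on the two generators by the same sign. Hence the Lefschetz numbers of $f$ on $(N_+,N_-)$ are the $L(f^k)$.

\emph{The chain complex.} By \cite[Theorem 8.1]{Mil}, $W$ has a handle decomposition with indices in $[2,n-2]$. Let $(C,\tau)$ be given by Proposition \ref{prop:chain}. The hypothesis on the traces says that
\[ \prod_k\det(t-\tau|_{C_k})^{(-1)^k}=\frac{\det(t-A_+)}{\det(t-A_-)} \]
up to a power of $t$. We make this an equality by adding zero rows and columns to $A_+$ or $A_-$, which does not affect the conclusion.

Let $S$ be the complex in $\mathcal E$ with zero differential given by $A_-$ in degree $3$ and $A_+$ in degree $4$. Apply Lemma \ref{lem:algebra} to $C\oplus S[1]$, obtaining $D$, $U$ and $L$. Let $E$ be the acyclic complex $S\oplus S[1]$ whose differential maps $S[1]$ identically onto $S$. Put $\widehat C=C\oplus E\oplus D$. Its degrees lie in $[2,n-2]$. In each degree, $U_k\subset U_k\oplus S_k\subset\widehat C_k$ are invariant subgroups, the last quotient is $L_k$, and
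\begin{equation}\label{eq:boundary}
\partial U_{k+1}\subset U_k\oplus S_k.
\end{equation}

As a complex of abelian groups, $E\oplus D$ is a sum of complexes $\Z\xrightarrow{\mathrm{id}}\Z$. We may therefore add cancelling pairs of handles so that the handle complex becomes $\widehat C$. The inclusion $C\subset\widehat C$ is a chain equivalence induced by an inclusion of skeleta, so it commutes up to chain homotopy with the maps induced by $f$. The map induced by $f$ on $\widehat C$ is thus chain homotopic to the endomorphism that $\widehat C$ carries as a complex in $\mathcal E$. By Proposition \ref{prop:chain}, we may assume that the two are equal.

\emph{The layers.} Choose bases of $L_k$ and $U_{k+1}$ in which the endomorphisms have the same matrix. The basis of $U_k$, the standard basis of $S_k$, and a lift of the basis of $L_k$ together form a basis of $\widehat C_k$. After handle slides, this is the basis given by the $k$--handles \cite[Theorem 7.6]{Mil}. Define
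\[ P_k=M_{k-1}\cup\{\text{handles of }U_k\},\qquad Q_k=P_k\cup\{\text{handles of }S_k\}. \]
Regions with no handles between them are taken to be equal, and empty layers are ignored. In particular $Q_2=N_-$ and $P_{n-2}=N_+$. For $3\leq k\leq n-3$, apply Proposition \ref{prop:single}(i.) to $(M_k,M_{k-1})$ to make $P_k$ and $Q_k$ trapping.

The layer $(N_+,N_-)$ is now divided into layers of two kinds. The layer $(P_{k+1},Q_k)$, for $2\leq k\leq n-3$, consists of the handles of $L_k$ and $U_{k+1}$. Its differential vanishes by \eqref{eq:boundary}, and $f$ acts on its two homology groups by the same matrix. Proposition \ref{prop:round} removes all its periodic points. The remaining layers are $(Q_3,P_3)$ and $(Q_4,P_4)$, on which $f$ acts by $A_-$ and $A_+$. Proposition \ref{prop:single}(ii.) applies to them and gives the stated count.
\end{proof}

\section{Construction of the aperiodic layers}\label{sec:round}

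In this section we prove Proposition \ref{prop:round}.

\subsection{Round handles}

We first make the attaching spheres of the $(i+1)$--handles disjoint from the belt spheres of the $i$--handles. Their intersection numbers vanish and the middle level is simply connected, so this is the Whitney trick \cite[Theorem 6.6]{Mil}. The extra condition needed in codimension $2$ holds. For $i=2$, the complement of the belt spheres is the complement of some circles in $\partial N_-$. For $i=n-3$, the complement of the attaching spheres is the complement of some circles in $\partial N_+$. Both are simply connected.

All the handles are now attached disjointly to $\partial N_-$. We use Asimov's fundamental lemma \cite{Asi}: an $i$--handle and an $(i+1)$--handle attached disjointly to a connected boundary can be replaced by one round handle
\[ R=\mathbb D^i\times\mathbb D^{n-1-i}\times\mathbb S^1,\qquad\text{attached along }\ \partial\mathbb D^i\times\mathbb D^{n-1-i}\times\mathbb S^1. \]
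The replacement is made by pushing a finger of the second attaching sphere along an arc and across the belt sphere of the first handle. The classes of the two old handles become those of $\mathbb D^i\times0\times\{\mathrm{pt}\}$ and $\mathbb D^i\times0\times\mathbb S^1$, once the factors are suitably oriented. Using disjoint arcs, we merge the $a$--th $i$--handle with the $a$--th $(i+1)$--handle for every $a$. Then $W$ is a collar with disjoint round handles $R_1,\dots,R_m$ attached.

Choose a function $F:W\to[0,1]$ with one critical circle in each $R_a$, all at the same level. Choose a descending g-radient--like field that equals $(u,-v,0)$ in the coordinates $(u,v,\theta)$ near these circles. Rescale it at $\partial W$ as before, and let $\psi_t$ be its flow. The angle $\theta$ extends to a $\psi$--invariant function on an invariant neighbourhood of the unstable and stable manifolds of the circles. These manifolds are
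\[ W^u_a\cong\R^i\times\mathbb S^1,\qquad W^s_a\cong\R^{n-1-i}\times\mathbb S^1, \]
with $\theta$ the projection to the second factor.

Let $X_a=f(W^u_a)$ and $Y_b=W^s_b$, and let $X$ and $Y$ be the respective unions. Both are closed submanifolds of $\Omega$, and $\Gamma=X\cap Y$ is compact. After a small modification they are transverse, so $\Gamma_{ab}=X_a\cap Y_b$ is a finite union of circles. Orient $X_a$ as the product $\R^i\times\mathbb S^1$, and coorient $Y_b$ by $\mathbb D^i$. This orients $\Gamma_{ab}$: a tangent vector $v$ is positive if $(w_1,\dots,w_i,v)$ is a positive basis of $TX_a$ whenever $(w_1,\dots,w_i)$ is positive for the coorientation.

Near $\Gamma$ there are two angles,
\[ \theta_1=\theta\circ f^{-1}+\alpha,\qquad\theta_2=\theta. \]
Our aim is to make them equal.

\begin{lemma}\label{lem:degree}
The maps $\theta_1,\theta_2:\Gamma_{ab}\to\mathbb S^1$ have the same total degree.
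\end{lemma}
\begin{proof}
The $(b,a)$ entry of $f_*$ on $H_i(N_+,N_-)$ is the intersection number of a fibre of $\theta_1|_{X_a}$ with $Y_b$. With the orientation above, this is the degree of $\theta_1|_{\Gamma_{ab}}$. The $(b,a)$ entry on $H_{i+1}(N_+,N_-)$ is the intersection number of $X_a$ with a fibre of $\theta_2|_{Y_b}$, which is the degree of $\theta_2|_{\Gamma_{ab}}$. The two entries are equal by hypothesis.
\end{proof}

\subsection{Joining the circles}

The two degrees may differ on an individual circle. We remedy this by ambient surgery on the intersection. The move is of the kind used by Hatcher and Quinn \cite{HQ}. We give the argument because we need it down to codimension $2$.

\begin{lemma}\label{lem:connected}
After a modification, $X$ and $Y$ are transverse and each $\Gamma_{ab}$ is empty or connected.
\end{lemma}
\begin{proof}
We first check that $\Omega\setminus(X\cup Y)$ is simply connected. The flow $\psi_t$ carries any loop in $\Omega\setminus Y$ into the union of $N_-\setminus f(N_-)$ and a collar of $\partial N_-$. This set is simply connected, hence so is $\Omega\setminus Y$. The flow $f\circ\psi_{-t}\circ f^{-1}$ and the region $N_+\setminus f(N_+)$ show in the same way that $\Omega\setminus X$ is simply connected. The codimensions of $X$ and $Y$ are $n-1-i\geq2$ and $i\geq2$. At least one of them is at least $3$, and the claim follows by general position.

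Let $x$ and $y$ lie on different components of $\Gamma_{ab}$. Since $X_a$ and $Y_b$ are connected and have dimension at least $3$, we can join $x$ to $y$ by embedded arcs $\beta_1\subset X_a$ and $\beta_2\subset Y_b$ that meet $\Gamma$ only at their ends and are not tangent to it there. Push the loop $\beta_1\cup\beta_2$ off $X\cup Y$ and fill it in the complement. By general position we obtain an embedded Whitney disc $\Delta\subset\Omega$, with corners at $x$ and $y$, whose interior misses $X\cup Y$.

There is a vector field $e$ near $\Delta$ with the following properties:
\begin{itemize}
\item it is nowhere tangent to $\Delta$,
\item it is tangent to $X$ and to $Y$,
\item it is a positive tangent vector of $\Gamma$ at $x$ and a negative one at $y$.
\end{itemize}
Indeed, the normal bundles of $\beta_1$ in $X$ and of $\beta_2$ in $Y$ have ranks $i\geq2$ and $n-1-i\geq2$, so $e$ can be chosen along $\partial\Delta$. It extends over $\Delta$ because $\pi_1(\mathbb S^{n-3})=0$, and then to a neighbourhood by a partition of unity.

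Let $H$ be a small hypersurface containing $\Delta$ and transverse to $e$. The flow of $e$ identifies a neighbourhood of $\Delta$ with $H\times(-\epsilon,\epsilon)$. In it, $X$ and $Y$ are products $X'\times(-\epsilon,\epsilon)$ and $Y'\times(-\epsilon,\epsilon)$. The submanifolds $X'$ and $Y'$ of $H$ have complementary dimensions $i$ and $n-1-i$, and they meet only at $x$ and $y$. Orient $X'$ so that its orientation followed by $e$ is that of $X$, and coorient $Y'$ as $Y$. The sign of an intersection point is then the sign of $e$ along $\Gamma$. So $x$ and $y$ have opposite signs.

Since $\dim H\geq6$, the disc $\Delta$ has a neighbourhood in $H$ given by the standard Whitney model \cite[Lemma 6.7]{Mil}. Let $\phi_s$, $s\in[0,1]$, be the Whitney isotopy, in which the two intersection points merge at a single non--degenerate instant $s_0$. Choose a compactly supported function $\mu:(-\epsilon,\epsilon)\to[0,1]$ with $\mu(0)=1$, taking the value $s_0$ exactly twice and with non--zero derivative there. Compose $f$ with $(w,z)\mapsto(\phi_{\mu(z)}(w),z)$.

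Transversality is preserved. The two segments $\{x,y\}\times(-\epsilon,\epsilon)$ of $\Gamma$ are replaced by two arcs, each running from the first segment to the second. The two circles have become one, and the rest of $\Gamma$ is unchanged. Repeating the move proves the lemma.
\end{proof}

Modifications do not change the action on homology. By Lemma \ref{lem:degree}, $\theta_1$ and $\theta_2$ are now homotopic as maps $\Gamma\to\mathbb S^1$.

\subsection{Matching the angles}

\begin{lemma}\label{lem:match}
After a modification, $\theta_1=\theta_2$ in a neighbourhood of $\Gamma$.
\end{lemma}
\begin{proof}
We first achieve equality on $\Gamma$. Suppose that $\dim Y\geq4$. Embed each $\Gamma_{ab}$ again in $Y_b\cong\R^{n-1-i}\times\mathbb S^1$, with second component $\theta_1$ and with first components that embed the circles disjointly in $\R^{n-1-i}$. The new embedding of $\Gamma$ is homotopic to the inclusion. It is therefore isotopic to it, as $\dim Y\geq4$. Extend this to a compactly supported isotopy of $\Omega$ that preserves $Y$, and compose $f$ with its end map. The new intersection is transverse and is the re--embedded copy of $\Gamma$. On it, $\theta_1=\theta_2$.

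If $\dim Y=3$, then $\dim X\geq4$. In that case we re--embed $\Gamma$ in $X$, with angle $\theta_2$, and compose $f$ with the inverse of the resulting diffeomorphism, which preserves $X$.

Now identify a neighbourhood of $\Gamma$ with the sum of its normal bundles in $X$ and in $Y$, so that $X$ and $Y$ are the two summands. Let $\pi_X$, $\pi_Y$ and $\pi_\Gamma$ be the projections, and set
\[ \Theta=\theta_1\circ\pi_X+\theta_2\circ\pi_Y-\theta_2\circ\pi_\Gamma. \]
Then $\Theta=\theta_1$ on $X$ and $\Theta=\theta_2$ on $Y$.

Regard $\Theta-\theta_1$ as a real function vanishing on $X$, and put $\theta^s=\theta_1+s(\Theta-\theta_1)$ for $s\in[0,1]$. Since $\theta_1|_X$ is a submersion, there is a vector field $V$, tangent to $X$, with $d\theta^s(V)>0$ near $\Gamma$ for all $s$. Cut off the time dependent field
\[ -\frac{\Theta-\theta_1}{d\theta^s(V)}\,V \]
outside a small neighbourhood of $\Gamma$. Its time one map $\phi$ fixes $X$ pointwise and satisfies $\Theta\circ\phi=\theta_1$ near $\Gamma$. In the same way we get $\chi$, fixing $Y$ pointwise, with $\Theta\circ\chi=\theta_2$ near $\Gamma$.

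Replace $f$ by $f'=\chi^{-1}\circ\phi\circ f$. The intersection does not change, because $\chi^{-1}(X)\cap Y=\chi^{-1}(X\cap Y)=\Gamma$. Near $f^{-1}(\Gamma)$ we have
\[ \theta\circ f'=\Theta\circ\phi\circ f=\theta_1\circ f=\theta+\alpha.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:round}]
Let $f$ be as in Lemma \ref{lem:match}, and let $g=\psi_T\circ f$. Consider a periodic orbit $(x_k)$ of $g$ in the layer. Put $y_k=f(x_k)$, so that $x_{k+1}=\psi_T(y_k)$.

No $y_k$ lies in $N_-$, so the $x_k$ avoid the neighbourhood $f^{-1}(N_-)$ of $N_-$. The $y_k$ lie in the compact subset $f(N_+)$ of $\Int N_+$. Hence there is $\epsilon>0$, independent of $T$ and of the orbit, such that the trajectory from $y_k$ to $x_{k+1}$ stays in $\{\epsilon\leq F\leq1-\epsilon\}$.

A trajectory that stays in this compact set for all positive time lies in some $W^s_b$. One that does so for all negative time lies in some $W^u_a$. By compactness, as $T\to\infty$ the points $y_k$ approach $\bigcup W^s_b$ and the points $x_k$ approach $\bigcup W^u_a$, uniformly and within that compact set. Thus $y_k=f(x_k)$ approaches $X\cap Y=\Gamma$. The same argument applies to isolated critical points. As $\psi_T\circ f$ is conjugate to $f\circ\psi_T$, it gives the claim used in Proposition \ref{prop:single}.

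For large $T$, all the $y_k$ therefore lie in the neighbourhood of Lemma \ref{lem:match}. Since $\theta$ is invariant under the flow,
\[ \theta(x_{k+1})=\theta(y_k)=\theta(x_k)+\alpha\qquad\text{for all }k. \]
This is impossible on a periodic orbit, because $\alpha$ is irrational.
\end{proof}

This completes the proof of Theorem \ref{thm:general}. Theorem \ref{thm:main} follows from it and from the Lefschetz theorem.

\section{Isotopy classes that force periodic points}

It remains to choose good matrices in Theorem \ref{thm:general}. Write
\[ Z(t)=\exp\Big(-\sum_{k\geq1}L(f^k)\frac{t^k}{k}\Big)=\prod_j\det(1-tf_*|_{H_j(M;\mathbb Q)})^{(-1)^j}=\frac{p(t)}{q(t)}, \]
where $p,q\in\Z[t]$ are coprime and $p(0)=q(0)=1$. The hypothesis of Theorem \ref{thm:general} is that $Z=\det(1-tA_+)/\det(1-tA_-)$. Every root of $pq$ is a pole of $-tZ'/Z=\sum L(f^k)t^k$. So $p$ and $q$ have no roots in $\{|t|<1/\lambda\}$, with $\lambda$ as in Corollary \ref{cor:growth}.

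\begin{proof}[Proof of Corollary \ref{cor:finite}]
Necessity is the theorem of \cite{SS1}. Suppose that $L(f^k)$ is bounded. The reciprocal roots of $pq$ are then algebraic integers whose conjugates all have modulus at most $1$. By Kronecker's theorem they are roots of unity. Hence $Z$ is a finite product $\prod(1-t^d)^{a_d}$ with $a_d\in\Z$.

Take $|a_d|$ copies of the cyclic permutation matrix of size $d$. Put them in $A_+$ if $a_d>0$ and in $A_-$ if $a_d<0$. Theorem \ref{thm:general} gives a diffeomorphism with exactly $|a_d|$ periodic orbits of least period $d$, for each $d$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:growth}]
Fix $r$ and $s$ with $1/(\lambda+\epsilon)<r<s<1/\lambda$. Write $p=\prod_{d\geq1}(1-t^d)^{b_d}$ with $b_d\in\Z$. M\"obius inversion gives $|b_d|\leq(\deg p)\lambda^d$, so the product converges uniformly on $\{|t|\leq s\}$. So does the product $(1-t^d)^{-1}=\prod_{j\geq0}(1+t^{2^jd})$. On this disc, $1/p$ is therefore a uniform limit of finite products of factors $1\pm t^d$.

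By Cauchy's estimates, there is one such product $c_1$ with
\[ p\,c_1=1-\sum_{k\geq1}h_kt^k,\qquad\sum_k|h_k|r^k<1. \]
The companion matrix $B_1$, with first row $(h_k)$ and ones below the diagonal, satisfies $\det(1-tB_1)=p\,c_1$. Also $\det(1-t|B_1|)=1-\sum|h_k|t^k$ has no roots in $\{|t|\leq r\}$. So $|B_1|$ has spectral radius less than $1/r$. Moreover $c_1=\det(1-t\Pi_1)$ for a signed permutation matrix $\Pi_1$.

Construct $c_2$, $B_2$ and $\Pi_2$ from $q$ in the same way. Since $Z=(p\,c_1)c_2/((q\,c_2)c_1)$, Theorem \ref{thm:general} applies with $A_+=B_1\oplus\Pi_2$ and $A_-=B_2\oplus\Pi_1$. It gives $\#\Fix(g^k)=O(r^{-k})$, as required.
\end{proof}

\end{document}
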